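\documentclass{amsart}
\usepackage{amssymb, latexsym}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\Q}{{\mathcal P}}
\newcommand{\Sc}{{\mathcal S}}
\newcommand{\tri}{{\bigtriangleup}}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Exact overlaps and conformal attractor sets]
{Exact overlaps and the dimension of nonlinear conformal attractor sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

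\begin{abstract}
The exact overlaps conjecture is proved for every conformal iterated
function system in $\C$ which is generated by finitely many algebraic
functions and is not conjugate to a system of similarities. This covers
polynomial, rational and M\"obius generators with arbitrary complex
coefficients. More precisely, the dimension of each self-conformal
measure is computed from its random walk entropy and its Lyapunov
exponent, with no separation condition. For general analytic generators
the same formula is obtained under doubly exponential separation. As an
example, the dimension of the attractor of every finite conformal system
of maps $z^2+c$, $0<|c|<1/4$, on a subdomain of $\{|z|<1/2\}$ is determined.
\end{abstract}

\maketitle

\section{Introduction and results}

Let $U\subset\C$ be a domain, let $K\subset U$ be compact, and let
$g_1,\dots,g_N$ be one-to-one analytic maps of $U$ into $K$. As
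in~\cite{St}, the semigroup $G=\langle g_1,\dots,g_N\rangle$ is called a
conformal iterated function system (IFS) on $(U,K)$. Its attractor is the
nonempty compact set $A=\bigcup_i g_i(A)$, which we always assume to have
more than one point. The pieces $g_i(A)$ may overlap in any way.

For a word $w=i_1\dots i_n$ put $g_w=g_{i_1}\circ\dots\circ g_{i_n}$, and
let $G_n$ be the set of maps $g_w$ with $|w|=n$. An \emph{exact overlap}
is an identity $g_w=g_{w'}$ between different words. Given a probability
vector $p=(p_1,\dots,p_N)$ with positive entries, a \emph{random word} is
one whose letters are independent with law $p$. The self-conformal
measure is the probability measure on $A$ with $\mu=\sum_i p_i\,g_i\mu$.
Its Lyapunov exponent and random walk entropy are
$$\chi=-\sum_i p_i\int\log|g_i'|\,d\mu,\qquad
h=\lim_{n\to\infty}\frac{H(g_{W_n})}n=\inf_n\frac{H(g_{W_n})}n,$$
where $H(g_{W_n})$ is the Shannon entropy of the map given by a random
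word $W_n$ of length $n$. Without exact overlaps,
$h=-\sum p_i\log p_i$. By a theorem of Feng and Hu (\cite{FH},
Theorem~2.8, applied to an iterate of the system), the local dimension of
$\mu$ exists and equals a constant $\dim\mu$ almost everywhere.

We call $G$ \emph{linear} if there is a one-to-one analytic
$\psi:U\to\C$ with $\psi\circ g_i=a_i\psi+b_i$ for all $i$ and some
constants $a_i,b_i$. Otherwise $G$ is \emph{nonlinear}. Put $d=1$ if $A$
lies in a one-dimensional real analytic submanifold of $\C$ (not
necessarily closed or connected), and $d=2$ if it does not.

\begin{theorem}\label{main}
Let $G=\langle g_1,\dots,g_N\rangle$ be a nonlinear conformal IFS which
satisfies at least one of the following conditions:

(I) each $g_i$ is algebraic, that is, $P_i(z,g_i(z))\equiv0$ for some
nonzero polynomial $P_i$ with complex coefficients;

(II) there is $C>1$ such that, for infinitely many $n$, all distinct
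maps $f,g\in G_n$ satisfy $\sup_A|f-g|\ge\exp(-C^n)$.

Then for every positive probability vector $p$,
$$\dim\mu=\min\{d,\,h/\chi\}.$$
\end{theorem}

Condition (I) makes no arithmetic demand on the coefficients and sets no
lower bound on the distance between distinct compositions. Exact
overlaps are allowed under either condition.

Let $s(G)$ be the zero of the pressure function
$s\mapsto\lim_n\frac1n\log\sum_{|w|=n}\sup_A|g_w'|^s$.

\begin{corollary}\label{sets}
If $G$ is as in Theorem~\ref{main} and has no exact overlaps, then
$\dim_HA=\min\{d,s(G)\}$.
\end{corollary}

In the plane nonlinearity cannot be omitted (Example~\ref{product}). On
the line, the formula $\dim\mu=\min\{1,h/\chi\}$ for every finite system
of contracting similarities is the main result of the recent
preprint~\cite{OA}. Combining it with Theorem~\ref{main} gives the next
statement, which is the only one here that depends on~\cite{OA}.

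\begin{corollary}\label{line}
Let $g_1,\dots,g_N$ be real analytic self-maps of a compact interval with
$0<|g_i'|<1$ and no common fixed point. If (I) or (II) holds, then
$\dim\mu=\min\{1,h/\chi\}$ for every positive $p$. If moreover there are
no exact overlaps, then $\dim_HA=\min\{1,s(G)\}$.
\end{corollary}

\begin{remark}
Conditions (I) and (II) are used only in Lemma~\ref{tame}. We do not know
whether they can be dropped. A nonlinear counterexample would need a
transcendental generator and, for every $C$ and all large $n$, two
distinct maps in $G_n$ within $\exp(-C^n)$ of each other on $A$.
\end{remark}

Stankewitz~\cite{St} proved that $A$ is uniformly perfect, and so has
positive dimension, however its pieces overlap. When the pieces are
disjoint the dimension is $s(G)$ (see~\cite{MU}). The exact overlaps
conjecture, first stated for similarities of the line, predicts that only
exact overlaps can push the dimension below its natural upper bound.
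Transversality arguments confirm this for almost every member of
suitable families (see~\cite{SSU}). For individual systems the
breakthrough was made by Hochman~\cite{Ho1,Ho2}, who treated similarities
under \emph{exponential separation}, that is, with $C^{-n}$ in place of
$\exp(-C^n)$ in (II). Under exponential separation, M\"obius maps were
treated by Hochman and Solomyak~\cite{HS} and by Rapaport and
Ren~\cite{RR}, and analytic maps of an interval by Rapaport~\cite{Ra2};
see also~\cite{BKT}. The absence of exact overlaps does not imply
exponential separation~\cite{Ba,BK}. For similarities of the line that
hypothesis was removed by Varj\'u~\cite{Va} for Bernoulli convolutions,
by Rapaport~\cite{Ra1} for algebraic ratios, and in~\cite{OA} in general.
Theorem~\ref{main} removes it for all nonlinear algebraic systems, on the
line and in the plane.

Several ideas in the proof are borrowed. Lemmas~\ref{scales},
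\ref{growth}, \ref{frozen} and~\ref{coarse} follow Hochman's entropy
method, as carried over to nonlinear maps in~\cite{HS,Ra2}.
Lemma~\ref{uni} is a form of the non-integrability condition of
Dolgopyat~\cite{Do} (compare~\cite{ARW}). Collecting contributions from
distant parts of a word at one scale is a theme of~\cite{BV,KK}. The new
step is in Section~3, where nonlinearity prevents such contributions from
cancelling, however small the scales they come from.

Section~2 collects the lemmas. Section~3 proves the theorem and its
corollaries. Section~4 treats the quadratic systems of~\cite{St},
continued fractions with complex digits, and a linear system for which
the formula fails.

\section{Definitions and basic facts}

In this section $G$ is nonlinear, $p$ is fixed and $\alpha=\dim\mu$.
Logarithms are to base $2$, and $\ln$ is the natural logarithm. The disc
of center $x$ and radius $r$ is $\tri(x,r)$. Unless otherwise stated, the
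positive constants $c,C$, and those implied by $O(\cdot)$ and $\asymp$,
depend only on $G$ and $p$.

Fix $z_0\in A$. The family $\Sc$ of univalent $f:U\to\C$ with $f(z_0)=0$
and $f'(z_0)=1$ is compact, by the theorems of Koebe and Hurwitz. Write
$T_f=f''/f'$. For all univalent $f$ on $U$ and all $x,y\in K$ it follows
that $T_f(x)=O(1)$ and
\begin{equation}\label{koebe}
\begin{gathered}
|f'(y)|\asymp|f'(x)|,\qquad |f(y)-f(x)|\asymp|f'(x)||y-x|,\\
f(y)-f(x)=f'(x)(y-x)\bigl(1+O(|y-x|)\bigr),\\
f'(y)/f'(x)=1+T_f(x)(y-x)+O(|y-x|^2).
\end{gathered}
\end{equation}
The same holds on any compact subset of $U$, with other constants. Put
$\rho_w=|g_w'(z_0)|$, and let $p_w$ be the probability of the word $w$.
The generators contract the hyperbolic metric of $U$ uniformly on $K$
(\cite{St}, Lemma~2.1). Hence there are $a>0$ and an integer $b\ge a$ with
\begin{equation}\label{rates}
c\,2^{-b|w|}\le\rho_w\le C\,2^{-a|w|},\qquad \rho_{vw}\asymp\rho_v\rho_w.
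\end{equation}
By the ergodic theorem, $-\frac1n\log\rho_{W_n}\to\chi$ in $L^1$. For
$t\ge0$ let $\Gamma_t$ consist of the words $w$ with $\rho_w\le2^{-t}$
which have no proper prefix with this property. Then
$\rho_w\asymp2^{-t}$ on $\Gamma_t$, and
$\mu=\sum_{w\in\Gamma_t}p_w\,g_w\mu$.

\begin{lemma}\label{frostman}
There is $\kappa>0$ such that $\mu(\tri(x,r))\le Cr^\kappa$ for all $x$
and $r$. In particular $A$ is infinite.
\end{lemma}

\begin{proof}
Take words $u_1,u_2$ of equal length $q$ with
$g_{u_1}(A)\cap g_{u_2}(A)=\emptyset$. By~\eqref{koebe}, a disc of radius
$r<c2^{-b|w|}$ misses one of $g_{wu_1}(A)$ and $g_{wu_2}(A)$. So, as long
as $r<c2^{-bjq}$, it meets $g_{W_{jq}}(A)$ with probability at most
$(1-\min_ip_i^q)^j$. Take the largest such $j$.
\end{proof}

\begin{lemma}\label{uni}
There are $q$ and $c>0$ with the following property. For each $x\in A$
there are words $u_1,u_2$ of length $q$ such that
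$|T_{f_1\circ g_{u_1}}(x)-T_{f_2\circ g_{u_2}}(x)|\ge c$ for all
univalent $f_1,f_2$ on $U$.
\end{lemma}

\begin{proof}
The chain rule gives
\begin{equation}\label{chain}
T_{f\circ g_u}-T_{g_u}=(T_f\circ g_u)\,g_u'=O(2^{-a|u|})
\end{equation}
on compact sets. So for each left-infinite word $\omega=\dots i_2i_1$ the
functions $T_{g_{i_n\dots i_1}}$ converge to an analytic function
$T_\omega$ on $U$. These limits are locally uniformly bounded, and
$T_{\omega i}=(T_\omega\circ g_i)g_i'+T_{g_i}$. Therefore
$\Omega(x)=\sup_{\omega,\omega'}|T_\omega(x)-T_{\omega'}(x)|$ is
continuous and $\Omega(g_i(x))|g_i'(x)|\le\Omega(x)$.

Suppose $\Omega$ vanishes at a point of $A$. The orbit of that point is
dense in $A$, so $\Omega=0$ on $A$, and all $T_\omega$ coincide on $U$.
Fix $\omega$ and let $\psi\in\Sc$ be a limit point of the normalized maps
$g_{i_n\dots i_1}$. Then $T_{\psi\circ g_i}=T_{\omega i}=T_\omega=T_\psi$,
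so that $\psi\circ g_i=a_i\psi+b_i$ and $G$ is linear. Thus
$\min_A\Omega>0$, and the lemma follows from~\eqref{chain} with $q$ large.
\end{proof}

\begin{lemma}\label{anti}
There is $\gamma>0$ such that the following holds. Let $u,u'$ be
independent random words of length $L$, let $y\in A$, and let $F$ be any
function from words of length $L$ to $\C\setminus\{0\}$. Then
$$\PP\bigl(|g_{uu'}'(y)/F(u)-1|\le\eta\bigr)\le C\eta^\gamma
\qquad\text{for all }\eta\ge2^{-aL}.$$
\end{lemma}

\begin{proof}
We may assume that $\eta$ is small, and hence that $L$ is large. Let
$u''$ be a third independent word of length $L$. Put $x=g_{u'}(y)$,
$x'=g_{u''}(y)$ and $\zeta=g_{u'}'(y)/g_{u''}'(y)$. For any word $w$ put
$Q_w=g_w'(x')/g_w'(x)$, so that $|Q_w|\asymp1$. By the Cauchy--Schwarz
inequality, the square of the probability in the lemma is at most the
probability that the event occurs for both $uu'$ and $uu''$. In that
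case
\begin{equation}\label{both}
|Q_u-\zeta|\le C\eta.
\end{equation}
The point $x'$ lies within $C2^{-aL}$ of a point with law $\mu$
independent of $x$. So $\PP(|x-x'|\le\eta^{1/2})\le C\eta^{\kappa/2}$.
Now fix $u',u''$ with $|x-x'|>\eta^{1/2}$.

Reveal $u$ from the right, $q$ letters at a time. Suppose that the
revealed suffix $w$ satisfies $q_0\le|w|\le\frac1{3b}\log\frac1\eta$,
where $q_0$ is a large constant. Note that $|w|\le L/3$. Put
$\delta=g_w(x')-g_w(x)$ and take $u_1,u_2$ from Lemma~\ref{uni} for the
point $g_w(x)$. For any words $v_1,v_2$,
$$Q_{v_ku_kw}=Q_w\bigl(1+T_{g_{v_ku_k}}(g_w(x))\,\delta+O(|\delta|^2)\bigr),
\qquad k=1,2.$$
As $q_0$ is large, these two numbers differ by at least $c|\delta|$, and
$|\delta|\ge c\eta^{5/6}$. So for at least one $k$, no word ending in
$u_kw$ satisfies~\eqref{both}. Each step therefore rules out~\eqref{both}
with conditional probability at least $\min_ip_i^q$. There are at least
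$c\log\frac1\eta$ steps, so~\eqref{both} has probability at most $\eta^c$.
\end{proof}

The next lemma says that, at most points, the difference of two maps in
$G_n$ is determined up to a small \emph{relative} error by $O(n)$ letters
of the point, no matter how small that difference is.

\begin{lemma}\label{tame}
Assume (I) or (II). There are an integer $B\ge1$ and an infinite set of
integers $n$ along which a random word $v$ of length $Bn$ has the
following property with probability tending to $1$. For all distinct
$f,g\in G_n$ the function $\varphi=f-g$ has no zero on $g_v(A)$, and for
all $x,x'\in g_v(A)$,
\begin{equation}\label{good}
|\varphi'(x)|\le2^{Bn}|\varphi(x)|,\qquad
\Bigl|\frac{\varphi(x')}{\varphi(x)}-1\Bigr|
\le\min\Bigl\{\frac12,\,2^{Bn}|x-x'|\Bigr\}.
\end{equation}
\end{lemma}

\begin{proof}
Fix open sets $A\subset V\Subset V'\Subset U$. Let
$r_0=\dist(V,\partial V')$, and let $Z_\varphi$ be the set of zeros of
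$\varphi$ in $V'$. We claim that for some $C_1$ and infinitely many $n$,
every $\varphi$ as above satisfies $\#Z_\varphi\le2^{C_1n}$ and
\begin{equation}\label{logder}
|\varphi'(x)/\varphi(x)|\le2^{C_1n}/r\qquad
\text{if }x\in V,\ 0<r\le r_0,\ \dist(x,Z_\varphi)\ge r.
\end{equation}
We may suppose that $\varphi$ is not constant.

Assume (I), and let $D$ bound the degrees of the $P_i$. Write $f=g_w$ and
$g=g_{w'}$. The functions $z$ and $g_u$, where $u$ runs over the suffixes
of $w$ and $w'$, generate a field $\mathbb F$ of degree at most $D^{2n}$
over $\C(z)$. It is the function field of a compact Riemann surface, on
which a non-constant $\phi\in\mathbb F$ has degree
$[\mathbb F:\C(\phi)]$. If $iu$ is one of the suffixes, then the equation
$P_i(g_u,g_{iu})=0$ gives $\deg g_{iu}\le D\deg g_u$. Hence
$\deg\varphi\le\deg f+\deg g\le2D^{3n}$. Distinct points of $U$ define
distinct points of the surface, so $\varphi$ takes each value at no more
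than $2D^{3n}$ points of $U$. In the situation of~\eqref{logder}, a
branch of $\ln\varphi$ exists on $\tri(x,r)$. By Bloch's theorem its
image contains a disc of radius $cr|\varphi'(x)/\varphi(x)|$. This disc
contains at most $2D^{3n}$ points of any one class modulo $2\pi i$, which
proves~\eqref{logder}.

Assume (II), and let $C_0$ be the constant there. The subharmonic
functions $C_0^{-n}\ln|\varphi|$ are uniformly bounded above on $U$, and
their maxima over $A$ are at least $-1$. Such a family is bounded in
$L^1_{\rm loc}(U)$ (\cite{Hor}, Theorem~4.1.9). Its Riesz masses are
therefore locally bounded, so $\varphi$ has $O(C_0^n)$ zeros $z_k$ in
$V'$, counted with multiplicity. The function
$\ln|\varphi(z)|-\sum_k\ln|z-z_k|$ is harmonic in $V'$ with $L^1$ norm
$O(C_0^n)$, so its gradient is $O(C_0^n)$ on $V$. This
gives~\eqref{logder} and proves the claim.

Let $Z$ be the union of the at most $N^{2n}$ sets $Z_\varphi$. Put
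$r=2^{-C_2n}$, where $\kappa C_2>C_1+2\log N$. By Lemma~\ref{frostman},
with probability tending to $1$ the set $g_v(A)$ contains a point at
distance at least $2r$ from $Z$. Choose $B$ with
$\min\{B,aB\}>C_1+C_2$. Then $g_v(A)$ has diameter $o(2^{-(C_1+C_2)n})$,
and~\eqref{logder} gives $|\varphi'/\varphi|\le2^{(C_1+C_2)n}$ on its
convex hull. Integration along segments yields~\eqref{good}.
\end{proof}

We turn to entropy. Let $\D_i$ be the partition of $\C$ into dyadic
squares of side $2^{-i}$, and let $\D_i(x)$ be the square containing $x$.
Write $H(\nu,i)$ for the entropy of a probability measure $\nu$ with
respect to $\D_i$. We use the following standard facts
(see~\cite{Ho1,Ho2}). Conditional entropy is concave in the measure, and
$H(\nu,\D_{i+m}|\D_i)\le2m$. The quantity $H(\nu,i)$ changes by $O(1)$
when points are moved by $O(2^{-i})$. It also changes by $O(1)$ under a
map which multiplies distances by factors $\asymp2^{-j}$, if $i$ is
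replaced by $i+j$. Convolution with a probability measure lowers it by at
most $O(1)$. If $\nu$ is supported in $\tri(0,R)$, then
\begin{equation}\label{multi}
H(\nu,\ell)=\frac1m\sum_{i=0}^{\ell}H(\nu,\D_{i+m}|\D_i)+O_R(m).
\end{equation}
Finally, $H(\mu,\ell)/\ell\to\alpha$, because $\mu$ has local dimension
$\alpha$ almost everywhere.

\begin{definition}
A random \emph{level $i$ component} of $\nu$ is obtained by choosing a
square of $\D_i$ according to $\nu$, conditioning $\nu$ on it, and
rescaling to the unit square. Let $V$ be a real subspace of $\C$, and let
$\pi$ be the orthogonal projection onto $V^\perp$. A probability measure
$\sigma$ is \emph{$(V,\epsilon)$-concentrated} if the
$\epsilon$-neighborhood of some translate of $V$ has mass at least
$1-\epsilon$. It is \emph{$(V,\epsilon,m)$-saturated} if
$H(\sigma,m)\ge H(\pi\sigma,m)+(\dim V-\epsilon)m$.
\end{definition}

\begin{theorem}[Hochman~\cite{Ho2}, Theorem 2.8]\label{inverse}
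Given $R,\epsilon>0$ and $m\ge1$, there is $\delta>0$ such that the
following holds for all large $\ell$. If $\nu,\theta$ are probability
measures on $\tri(0,R)$ and $H(\theta*\nu,\ell)<H(\nu,\ell)+\delta\ell$,
then there are real subspaces $V_0,\dots,V_\ell$ of $\C$ with this
property. For $i$ uniform in $\{0,\dots,\ell\}$, with probability greater
than $1-\epsilon$ the level $i$ component of $\nu$ is
$(V_i,\epsilon,m)$-saturated and that of $\theta$ is
$(V_i,\epsilon)$-concentrated.
\end{theorem}

\begin{lemma}\label{scales}
Let $\nu=f\mu$ with $f\in\Sc$.

(a) For all $i,m\ge0$ we have $H(\nu,\D_{i+m}|\D_i)\ge H(\mu,m)-C$.

(b) If $\alpha<d=2$, there is $\delta_0>0$ such that for all large $m$,
all $i\ge m$ and all orthogonal projections $\pi$ onto lines,
$$H(\nu,\pi^{-1}\D_{i+m}|\D_i)\ge(\alpha-1+\delta_0)m.$$
Neither $\delta_0$ nor the threshold for $m$ depends on $f$.
\end{lemma}

\begin{proof}
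For (a), decompose $\mu$ over $\Gamma_i$ and use concavity
and~\eqref{koebe}.

For (b), take $u_1,u_2$ from Lemma~\ref{uni} for the point $z_0$. For
each $\phi\in\Sc$ the function
$Q_\phi=(\phi\circ g_{u_1})'/(\phi\circ g_{u_2})'$ has
$Q_\phi'(z_0)\ne0$. If $Q_\phi$ were real on $A$, then some $g_v(A)$ near
$z_0$ would lie in an analytic arc, and applying $g_v^{-1}$ would give
$d=1$. By compactness of $\Sc$ we get $\max_A|\mathrm{Im}\,Q_\phi|\ge c$.
On $A$ the functions $Q_\phi$ are uniformly bounded and uniformly
Lipschitz. So the arguments of $(\phi\circ g_{u_1})'$ and
$(\phi\circ g_{u_2})'$ differ by at least $c$, modulo a half turn, on the
intersection of $A$ with a disc of fixed radius centered in $A$. Such
discs have $\mu$-measure bounded below.

Decompose $\mu$ over the words $wuv$ with $w\in\Gamma_{i-m}$, $|u|=q$ and
$v\in\Gamma_m$. The map $F=f\circ g_{wu}$ is affine on $g_v(A)$ up to an
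error $O(2^{-i-m})$. Hence the piece $Fg_v\mu$ has conditional entropy
$H(\pi(\zeta\cdot g_v\mu),2m)+O(1)$, where $\zeta=F'/|F'|$ at $g_v(z_0)$.
The measure $g_v\mu$ has support of diameter $O(2^{-m})$, and
$H(g_v\mu,2m)=\alpha m+o(m)$. So each of its projections has entropy at
least $(\alpha-1)m-o(m)$ at level $2m$. Of two projections at an angle at
least $c$, one has entropy at least $\alpha m/2-o(m)$. Apply the previous
paragraph to the normalization of $f\circ g_w$. It shows that the second
bound holds for pieces whose total weight is bounded below. Since
$\alpha/2>\alpha-1$, concavity gives (b).
\end{proof}

\begin{lemma}\label{growth}
Suppose $\alpha<d$. Given $R,\epsilon>0$ there is $\delta>0$ such that for
all large $\ell$, all $f\in\Sc$ and all probability measures $\theta$ on
$\tri(0,R)$,
$$H(\theta,\ell)\ge\epsilon\ell\quad\Longrightarrow\quad
H(\theta*f\mu,\ell)\ge(\alpha+\delta)\ell.$$
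\end{lemma}

\begin{proof}
Put $\nu=f\mu$, so that $H(\nu,\ell)=(\alpha+o(1))\ell$ uniformly in $f$.
Enlarge $R$ so that $\tri(0,R)$ supports $\nu$. Take $\tau>0$ small and
then $m$ large. It suffices to show that the conclusion of
Theorem~\ref{inverse}, with parameters $R,\tau^2,m$, implies
$H(\theta,\ell)<\epsilon\ell$ for large $\ell$.

Call $i\ge m$ typical if, given $i$, the event in that theorem has
probability at least $1-\tau$. All but a proportion $\tau+o(1)$ of the
levels are typical. Put $h_i=\frac1mH(\nu,\D_{i+m}|\D_i)$. By
Lemma~\ref{scales}(a), $h_i\ge\alpha-\tau$ for all $i$. If $i$ is typical
and $\dim V_i\ge d$, then $h_i\ge d-O(\tau)$. If $i$ is typical, $d=2$
and $\dim V_i=1$, then $h_i\ge\alpha+\delta_0-O(\tau)$ by
Lemma~\ref{scales}(b). By~\eqref{multi} the average of the $h_i$ is
$\alpha+o(1)$. So $V_i=\{0\}$ for all but a proportion $O(\tau)$ of the
levels.

A $(\{0\},\tau^2)$-concentrated component has entropy $O(1)$ at level
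$m'=\lfloor\log(1/\tau)\rfloor$. Applying~\eqref{multi} to $\theta$ with
$m'$, we get $H(\theta,\ell)/\ell=O(\tau+1/m')+o(1)$. This is less than
$\epsilon$ if $\tau$ is small.
\end{proof}

Let $\omega$ be an infinite random word, $\omega|n$ its prefix of length
$n$, and $X=\lim g_{\omega|n}(z_0)$ the point it codes, which has law
$\mu$. Put
$$S_n=\lfloor-\log\rho_{\omega|n}\rfloor,\qquad
\iota(i,j)=\log\frac{\mu(\D_i(X))}{\mu(\D_j(X))}\quad(i\le j).$$

\begin{lemma}\label{window}
As $\ell\to\infty$, uniformly in the integer $t\ge0$,
$$\liminf_{n\to\infty}\E\,\iota(S_n+t,S_n+t+\ell)\le(\alpha+o(1))\ell.$$
\end{lemma}

\begin{proof}
Each square has four children, so $\E\,\iota(i,i+1)^2\le C$. Fix
$\epsilon>0$ and put $k=\lceil(1+\epsilon)\ell/\chi\rceil$. For large
$\ell$ we always have $S_{n+k}\ge S_n$. Call $n$ regular if
$S_{n+k}\ge S_n+\ell$. The probability that $n$ is irregular is at most
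some $\beta(\ell)$ which tends to $0$ as $\ell\to\infty$.

Fix $t$ and $\ell$, and consider the intervals $[S_n+t,S_n+t+\ell)$ for
$n\le n_1$, where $n_1\to\infty$. They lie in a fixed range of $O(n_1)$
integers, and with probability $1-o(1)$ they all lie below
$(1+\epsilon)\chi n_1$. Those belonging to regular $n$ in one residue
class modulo $k$ are disjoint. So the expected sum of $\iota$ over the
regular intervals is at most
$$k\bigl(H(\mu,\lceil(1+\epsilon)\chi n_1\rceil)+o(n_1)\bigr)
=k\bigl((1+\epsilon)\alpha\chi+o(1)\bigr)n_1.$$
Here the exceptional event is handled by the second moment bound.

Let $b_i$ count the irregular intervals containing $i$. Then
$b_i\le C\ell$ by~\eqref{rates}, and $\E\sum b_i\le\beta(\ell)\ell n_1$.
The Cauchy--Schwarz inequality gives
$\E\sum b_i\,\iota(i,i+1)\le C\beta(\ell)^{1/2}\ell n_1$. Add the two
bounds and divide by $n_1$. The lower limit in the lemma is then at most
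$((1+\epsilon)^2\alpha+C\beta(\ell)^{1/2})\ell+O(1)$.
\end{proof}

In the next lemma it is essential that the length of the word is
unrestricted.

\begin{lemma}\label{frozen}
Suppose $\alpha<d$. For each $\epsilon>0$ there is $\ell_0$ such that the
following holds for all integers $t\ge\ell\ge\ell_0$ and $n\ge1$. Let $z$
have law $\mu$, and let $W$ be a random word of length $n$ independent of
$z$. Let $\F$ be a $\sigma$-algebra for which $z$ and two further complex
random variables $\zeta$ and $D\ne0$ are measurable. If almost surely
$$|g_W(z)-\zeta|\le4\cdot2^{-t}|D|,\qquad|g_W'(z)/D-1|\le4\cdot2^{-\ell},$$
then
$$H\Bigl(\D_{t+\ell}\Bigl(\frac{g_W(z)-\zeta}D\Bigr)\Bigm|\F\Bigr)
\le\epsilon\ell.$$
\end{lemma}

\begin{proof}
Using $z$ and independent randomness, choose $v\in\Gamma_t$ so that
$(v,z)$ is distributed like the $\Gamma_t$-prefix of an infinite random
word together with the point that word codes. Then $z\in g_v(A)$, $v$ is
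independent of $W$, and adjoining $v$ to $\F$ does not change the
conditional law of $W$. Independently of everything else, take a random
word $W'$ of length $n'$ and an infinite random word $\omega'$ coding a
point $z'$. Then $\omega=W'Wv\omega'$ is an infinite random word, and it
codes $X=g_{W'Wv}(z')$. Let $\F'$ be generated by $\F$, $v$ and $W'$.

Put $f=(g_v-g_v(z_0))/g_v'(z_0)\in\Sc$ and
$\xi=(g_W(z)-\zeta)/(Dg_v'(z_0))=O(1)$. By~\eqref{koebe} and the
hypotheses,
$$g_{Wv}(z')=\zeta+D\,(g_v(z_0)-z)
+Dg_v'(z_0)\bigl(\xi+f(z')+O(2^{-\ell})\bigr).$$
Given $\F'$, the variables $\xi$ and $z'$ are independent. Let $\theta$
be the conditional law of $\xi$, which does not depend on $W'$. The
integer $j=t+\lfloor-\log(\rho_{W'}|D|)\rfloor$ is $\F'$-measurable, and
$|j-S_{n'+n}-t|\le j_0$ for a constant integer $j_0$. By the last display
and~\eqref{koebe} for $g_{W'}$, the conditional law $\nu$ of $X$ has
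support of diameter $O(2^{-j})$, and
$$H(\theta*f\mu,\ell)=H(\nu,\D_{j+\ell-j_0}|\D_{j+j_0})+O(1).$$
By Gibbs' inequality, the conditional entropy on the right is at most
$\E[\iota(j+j_0,j+\ell-j_0)\,|\,\F']$. Hence
$$\E\,H(\theta*f\mu,\ell)\le\E\,\iota(S_{n'+n}+t,S_{n'+n}+t+\ell)+O(1).$$
Letting $n'\to\infty$ and using Lemma~\ref{window}, we see that the left
side is at most $(\alpha+o(1))\ell$.

On the other hand $H(\theta*f\mu,\ell)\ge(\alpha-o(1))\ell$ always. By
Lemma~\ref{growth} it is at least $(\alpha+\delta)\ell$ when
$H(\theta,\ell)\ge\epsilon\ell/2$. This event must therefore have
probability $o(1)$. As $H(\theta,\ell)\le2\ell+O(1)$, we get
$\E\,H(\theta,\ell)\le(\epsilon/2+o(1))\ell$. Up to $O(1)$, this
expectation is the entropy in the statement. All error terms are uniform
in $t$, $n$ and $\F$.
\end{proof}

\begin{lemma}\label{coarse}
Suppose $\alpha<d$. Let $z$ have law $\mu$ and be independent of $W_n$.
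For every fixed positive integer $M$,
$$H\bigl(\D_{Mn}(g_{W_n}(z))\bigm|z\bigr)\le(\alpha\chi+o(1))n.$$
\end{lemma}

\begin{proof}
Write $g=g_{W_n}$. Fix $\tau>0$, and put $\ell=\lceil\tau n\rceil$ and
$i=\lfloor-\log|g'(z)|\rfloor$. For $j\ge1$ let
$Y_j=\bigl(i,\ \D_{i+\ell}(g'(z)),\ \D_{i+j\ell}(g(z))\bigr)$. The integer
$i$ takes $O(n)$ values, $i/n\to\chi$ in $L^1$, and $g(z)$ has law $\mu$.
Thus $H(Y_1)\le\alpha\chi n+4\ell+o(n)$.

Apply Lemma~\ref{frozen} with $t=j\ell$, with $\F$ generated by $z$ and
$Y_j$, and with $D$ and $\zeta$ the centers of the two squares in $Y_j$.
It gives $H(Y_{j+1}|Y_j,z)=o(n)$. Summing over $j\le\lceil M/\tau\rceil$
bounds the entropy in the lemma by $(\alpha\chi+4\tau+o(1))n$, and $\tau$
is arbitrary.
\end{proof}

\section{Proofs of the Theorem and Corollaries}

\begin{proof}[Proof of Theorem~\ref{main}]
Clearly $\alpha\le d$. Conditioning on the map $g_{W_n}$ gives
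$$H(\mu,\lceil\chi n\rceil)\le
H(g_{W_n})+2\,\E|\chi n+\log\rho_{W_n}|+O(1)=hn+o(n),$$
so $\alpha\le h/\chi$. Suppose, for a contradiction, that $\alpha<d$ and
$\alpha\chi<h$. Put $c_0=\min\{1,(h-\alpha\chi)/2\}$.

Here is the plan. By Lemma~\ref{coarse}, a word of length $n$ hides
entropy $c_0n$ at very small scales, over which we have no control. We
string together many such words, separated by other letters. From each
word we take the entropy in one window of scales. Its position in the
string moves this window onto a common one, and together the windows
cover all the small scales. The separating letters multiply the
contributions by random factors, and by Lemma~\ref{anti} cancellation is
then unlikely. So entropy of order $n$ becomes visible within $O(n)$
consecutive scales, which Lemma~\ref{frozen} forbids.

Take $B$ from Lemma~\ref{tame}. We fix a large integer $M$, and then let
$n\to\infty$ along the set given by that lemma. The constants $c,C$ below
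do not depend on $M$ or $n$. Put
$$L=Mn,\qquad m=n+Bn+2L,\qquad\lambda=2bm,\qquad\eta_0=2^{-aL/2}.$$

\smallskip
\emph{Step 1: the hidden entropy.}
Call a word $v$ of length $Bn$ good if it has the property in
Lemma~\ref{tame}. For good $v$ and each integer $r$, let $\Q_v(r)$ be the
partition of the words of length $n$ into the classes of the equivalence
relation generated by
$$|g_w(g_v(z_0))-g_{w'}(g_v(z_0))|\le2^{-r}.$$
For other $v$, let $\Q_v(r)$ be the partition according to the map $g_w$.
In both cases $\Q_v(r+1)$ refines $\Q_v(r)$. There is $r_*=r_*(n)$ such
that, for $r\ge r_*$, every $\Q_v(r)$ is the partition according to the
map. Let $e(r)$ be the entropy of $\Q_v(r)$ for the weights $p_w$,
averaged over a random $v$. Then $e$ is nondecreasing,
$0\le e\le n\log N$, and $e(r_*)=H(g_{W_n})\ge hn$.

Let $v$ be good and $z\in g_v(A)$. By~\eqref{good}, the square
$\D_{r+2}(g_w(z))$ determines the class of $w$ in $\Q_v(r)$. The other $v$
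contribute $o(n)$ to $e(r)$. Since $10\lambda$ is a fixed multiple of $n$,
Lemma~\ref{coarse} gives $e(10\lambda)\le(\alpha\chi+o(1))n$. Thus for
large $n$,
\begin{equation}\label{hidden}
e(r_*)-e(10\lambda)\ge c_0n.
\end{equation}

\smallskip
\emph{Step 2: resampling a long word.}
Fix an integer $k>r_*$. Let $z$ have law $\mu$. For $1\le j\le k$ let
$w_j,v_j,u_j,u_j'$ be random words of lengths $n,Bn,L,L$. All these
choices are independent, and $\F$ is the $\sigma$-algebra they generate.
Starting from $x_0=z$ and $D_0=1$, put
$$y_j=g_{v_ju_ju_j'}(x_{j-1}),\qquad x_j=g_{w_j}(y_j),\qquad
D_j=g_{w_jv_ju_ju_j'}'(x_{j-1})\,D_{j-1}.$$
For $1\le j\le k+1$ put $r_j=10\lambda+\lfloor-\log|D_{j-1}|\rfloor$.
By~\eqref{rates}, for large $n$,
\begin{equation}\label{levels}
am/2\le r_{j+1}-r_j\le\lambda,\qquad
2^{r_j-10\lambda}\le|D_j|^{-1}\le2^{r_j-9\lambda+1}.
\end{equation}
So the intervals $[r_j,r_j+\lambda)$ cover $[10\lambda,r_*)$, and no
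integer lies in more than $20b/a+1$ of the intervals
$[r_j,r_j+5\lambda)$. By~\eqref{hidden}, for every outcome,
\begin{equation}\label{flux}
c_0n\le\sum_{j=1}^k\bigl(e(r_j+\lambda)-e(r_j)\bigr)
\le\sum_{j=1}^k\bigl(e(r_j+5\lambda)-e(r_j)\bigr)\le Cn.
\end{equation}

Given $\F$, choose $\tilde w_j$ and $\hat w_j$ in the class of $w_j$ in
$\Q_{v_j}(r_j)$, with probabilities proportional to $p_w$. These $2k$
choices are conditionally independent. Let $\B_j$ be generated by $z$ and
all the words, resampled or not, with index at most $j$. The level $r_j$
is $\B_{j-1}$-measurable, and the partition does not depend on $u_j$ or
$u_j'$. Hence, given $\B_{j-1}$:
\begin{itemize}
\item[(i)] $\tilde w_j,v_j,u_j,u_j'$ are independent random words;
\item[(ii)] $(u_j,u_j')$ is independent of $(v_j,w_j,\tilde w_j,\hat w_j)$.
\end{itemize}
By (i),
$\widetilde W=(\tilde w_kv_ku_ku_k')\cdots(\tilde w_1v_1u_1u_1')$ is a
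random word of length $km$ which is independent of $z$. Define
$\widehat W$ in the same way.

\smallskip
\emph{Step 3: linearization.}
Let $i\ge0$ be an integer. Suppose that for each $j$ the words
$w_j',w_j''$ lie in one class of $\Q_{v_j}(r_j+i)$. We claim that
\begin{equation}\label{sum}
\sum_{j=1}^k\frac{|g_{w_j'}(y_j)-g_{w_j''}(y_j)|}{|D_j|}\le2^{-8\lambda-i}.
\end{equation}
If the $j$th term is nonzero, then $v_j$ is good. Define the integer
$t_j$ by
$$2^{-t_j-1}<|(g_{w_j'}-g_{w_j''})(g_{v_j}(z_0))|\le2^{-t_j}.$$
It is determined by three words of total length $(B+2)n$, so it has at
most $N^{(B+2)n}$ possible values. A class has at most $N^n$ members, so
$2^{r_j-t_j}\le2N^n2^{-i}$. By~\eqref{good} and~\eqref{levels}, the $j$th
term is at most $4\cdot2^{-9\lambda}2^{r_j-t_j}$. The $r_j$ are distinct
integers, so the terms with a given value of $t_j$ add up to at most
$16N^n2^{-9\lambda-i}$. This proves~\eqref{sum}, provided that $M$ is so
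large that $16N^{(B+3)n}\le2^\lambda$.

Put $\tilde\xi_j=(g_{\tilde w_j}(y_j)-x_j)/D_j$. Then
$\sum|\tilde\xi_j|\le2^{-8\lambda}$ by~\eqref{sum}. Let $F_j$ be the map
given by the blocks of $\widetilde W$ with indices $k,\dots,j+1$. Thus
$F_0=g_{\widetilde W}$ and $F_k$ is the identity. Put $X_j=F_j(x_j)$ and
$E_j=F_j'(x_j)D_j$. Then $X_{j-1}=F_j(x_j+D_j\tilde\xi_j)$ and
$|D_j|\le1$. By~\eqref{koebe}, \eqref{rates} and the first inequality
in~\eqref{good},
\begin{gather*}
X_{j-1}-X_j=E_j\tilde\xi_j\bigl(1+O(|\tilde\xi_j|)\bigr),\\
\frac{E_{j-1}}{E_j}
=\frac{F_j'(x_j+D_j\tilde\xi_j)}{F_j'(x_j)}\cdot
\frac{g_{\tilde w_j}'(y_j)}{g_{w_j}'(y_j)}
=1+O\bigl(2^{(B+b)n}|\tilde\xi_j|\bigr).
\end{gather*}
As $(B+b)n\le\lambda$ and $E_k=D_k$, we get
$E_j/D_k=1+O(2^{-7\lambda})$ for all $j$. Summing the first line gives
\begin{equation}\label{linear}
\frac{g_{\widetilde W}'(z)}{D_k}=1+O(2^{-7\lambda}),\qquad
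\frac{g_{\widetilde W}(z)-x_k}{D_k}
=\sum_{j=1}^k\tilde\xi_j+O(2^{-15\lambda}).
\end{equation}
Let $\widetilde Y=\D_{13\lambda}((g_{\widetilde W}(z)-x_k)/D_k)$, and
define $\hat\xi_j$ and $\widehat Y$ likewise. Lemma~\ref{frozen} applies
with $\zeta=x_k$, $D=D_k$, $t=7\lambda$ and $\ell=6\lambda$. It shows
that, for fixed $M$,
\begin{equation}\label{small}
H(\widetilde Y\,|\,\F)=o(n).
\end{equation}

\smallskip
\emph{Step 4: cancellation is unlikely.}
Let $\mathcal E$ be the event that, for some $j$, the words $\tilde w_j$
and $\hat w_j$ lie in different classes of $\Q_{v_j}(r_j+\lambda)$. We
show that if $M$ is large enough, then
\begin{equation}\label{collision}
\PP\bigl(\mathcal E\text{ and }\widetilde Y=\widehat Y\bigr)\le2^{-n}.
\end{equation}

Call $j$ active if $\tilde w_j$ and $\hat w_j$ lie in different classes
of the finer partition $\Q_{v_j}(r_j+5\lambda)$. Two independent samples
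of a discrete law differ with probability at most its entropy. Therefore
$\pi_j=\PP(j\text{ is active}\,|\,\B_{j-1})$ is at most
$e(r_j+5\lambda)-e(r_j)$, and~\eqref{flux} gives $\sum\pi_j\le Cn$ for
every outcome.

Put $\delta_j=\tilde\xi_j-\hat\xi_j$, and let $\sigma_j$ be the sum of the
$\delta_i$ over the active $i\le j$. If $j$ is active and
$\sigma_{j-1}\ne0$, put
$$\Lambda_j=\min\bigl\{\eta_0^{-1},\
\max\{1,|\sigma_{j-1}|/|\sigma_j|\}\bigr\},$$
where division by zero gives $\infty$. Otherwise put $\Lambda_j=1$.

Condition on $\B_{j-1}$ and on $v_j,w_j,\tilde w_j,\hat w_j$, and suppose
that $j$ is active and $\sigma_{j-1}\neq0$. Then $v_j$ is good, and
$$\delta_j=\frac{\Phi(g_{u_ju_j'}(x_{j-1}))}{g_{u_ju_j'}'(x_{j-1})},
\qquad\text{where}\quad
\Phi=\frac{(g_{\tilde w_j}-g_{\hat w_j})\circ g_{v_j}}
{g_{w_jv_j}'\,D_{j-1}}.$$
The function $\Phi$ is now fixed. By~\eqref{good} and~\eqref{koebe},
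replacing its argument by $g_{u_j}(z_0)$ changes its value by a factor
$1+O(2^{Bn-aL})$. This is $1+O(\eta_0)$ if $aM\ge2B$. Hence, for small
$\eta\ge\eta_0$, the inequality
$|\sigma_{j-1}+\delta_j|\le\eta|\sigma_{j-1}|$ implies
$$\bigl|g_{u_ju_j'}'(x_{j-1})/F(u_j)-1\bigr|\le C\eta,
\qquad\text{where}\quad F(u)=-\Phi(g_u(z_0))/\sigma_{j-1}.$$
By (ii) and Lemma~\ref{anti}, this has conditional probability at most
$C\eta^\gamma$. Since $\Lambda_j\le\eta_0^{-1}$, the conditional
expectation of $\Lambda_j^{\gamma/2}$ is at most $C$. It follows that
$\E[\Lambda_j^{\gamma/2}\,|\,\B_{j-1}]\le1+C\pi_j$. So
$\prod_{i\le j}\Lambda_i^{\gamma/2}/(1+C\pi_i)$ is a supermartingale, and
$\E\prod_j\Lambda_j^{\gamma/2}\le2^{Cn}$. By Markov's inequality,
$$\PP\Bigl(\prod_j\Lambda_j\ge\eta_0^{-1}\Bigr)
\le2^{Cn-\gamma aMn/4}\le2^{-n}$$
if $M$ is large. This is the last condition on $M$.

Suppose now that $\mathcal E$ occurs and $\prod\Lambda_j<\eta_0^{-1}$.
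Then no $\Lambda_j$ has been truncated, so
$|\sigma_k|\ge\eta_0\max_j|\sigma_j|$. An index $j$ which witnesses
$\mathcal E$ is active, and $|\delta_j|\ge2^{-11\lambda-1}$
by~\eqref{good} and~\eqref{levels}. Thus
$$|\sigma_k|\ge\eta_0\,2^{-11\lambda-2}\ge2^{-12\lambda}.$$
By~\eqref{sum} with $i=5\lambda$, the sum of $|\delta_j|$ over the
inactive $j$ is at most $2^{-13\lambda}$. Now~\eqref{linear} gives
$|g_{\widetilde W}(z)-g_{\widehat W}(z)|\ge2^{-12\lambda-1}|D_k|$, and so
$\widetilde Y\ne\widehat Y$. This proves~\eqref{collision}.

\smallskip
\emph{Step 5: the entropy is visible.}
Let $2^{-J_j}$ be the weight of the class of $\tilde w_j$ in
$\Q_{v_j}(r_j+\lambda)$, divided by the weight of its class in
$\Q_{v_j}(r_j)$. Put $J=\sum J_j$. Given $\F$ and $\widetilde W$, the
probability that $\mathcal E$ fails is $2^{-J}$. We have $0\le J_j\le Cn$,
and by (i),
$$\E[J_j\,|\,\B_{j-1}]=e(r_j+\lambda)-e(r_j).$$
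So~\eqref{flux} gives $\E J\ge c_0n$ and
$$\E J^2=\sum_j\E J_j^2
+2\sum_i\E\Bigl[J_i\sum_{j>i}\E[J_j\,|\,\B_{j-1}]\Bigr]\le Cn\,\E J.$$
By the Paley--Zygmund inequality, $\PP(J\ge c_0n/2)\ge c$.

Let $\beta$ be the probability of the event in~\eqref{collision}, given
$\F$ and $\widetilde W$. Then $\beta\le2^{-n/2}$ outside an event of
probability at most $2^{-n/2}$. Hence, with probability at least
$c-2^{-n/2}$,
$$\PP(\widehat Y=\widetilde Y\,|\,\F,\widetilde W)
\le2^{-J}+\beta\le2^{1-c_0n/2}.$$
Given $\F$, the variables $\widetilde Y$ and $\widehat Y$ are independent
and have the same law. Therefore
$$H(\widetilde Y\,|\,\F)
=-\E\log\PP(\widehat Y=\widetilde Y\,|\,\F,\widetilde W)
\ge(c-2^{-n/2})(c_0n/2-1).$$
For large $n$ this contradicts~\eqref{small}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{sets}]
Put $s=s(G)$. Since $\rho_{vw}\asymp\rho_v\rho_w$, we have
$\sum_{|w|=n}\rho_w^s\asymp1$. Covering $A$ by the sets $g_w(A)$ gives
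$\dim_HA\le s$, and clearly $\dim_HA\le d$.

Fix $n$ and consider the system generated by the $g_w$ with $|w|=n$. It
has attractor $A$ and no exact overlaps. It is also nonlinear. Indeed, a
map $\psi$ which linearizes the $n$th iterate of $g_1$ is an affine
function of the Koenigs function of $g_1$, and so it linearizes $g_1$. If
it also linearizes $g_1^{n-1}\circ g_i$, then it linearizes $g_i$.
Condition (I) passes to the new system. So does (II), since by composing
on the left with fewer than $n$ copies of $g_1$ we can round the lengths
in (II) down to multiples of $n$.

Give $g_w$ a weight $p_w'$ proportional to $\rho_w^s$, and put
$\chi_n=-\sum p_w'\log\rho_w$. The Lyapunov exponent is $\chi_n+O(1)$,
the entropy is $s\chi_n+O(1)$, and $\chi_n\to\infty$. By
Theorem~\ref{main}, $A$ carries measures whose dimensions tend to
$\min\{d,s\}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{line}]
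On a thin convex neighborhood of the interval, $|g_i'|<1$ and
$\mathrm{Re}\,g_i'\ne0$. So the maps form a conformal IFS with $d=1$. If
it is nonlinear, Theorem~\ref{main} applies. If it is linear, we may take
$\psi$ to be the Koenigs function of $g_1$, which is real on the
interval. It conjugates $G$ to a system of real similarities and
preserves $\dim\mu$, $h$ and $\chi$, so the result of~\cite{OA} applies.
The statement about $A$ follows as in the proof of Corollary~\ref{sets}.
\end{proof}

\section{Examples}

The number $d$ is often easy to find. Suppose $g\in G$ fixes $x$, and let
$y\in A\setminus\{x\}$. Then $(g^{n+1}(y)-x)/(g^n(y)-x)\to g'(x)$, and if
$d=1$ this limit is real. So $d=2$ as soon as one element of $G$ has a
non-real multiplier.

\begin{example}\label{quadratic}
Let $g_i(z)=z^2+c_i$, where $N\ge2$ and the $c_i$ are distinct with
$0<|c_i|<1/4$. Suppose that these maps form a conformal IFS on a domain
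$U\subset\tri(0,1/2)$. This is the case in Example~4.1 of~\cite{St}, and
also whenever all $c_i$ lie in $(0,1/4)$. We claim that, with no
exceptional parameters,
$$\dim_HA=\begin{cases}
\min\{1,s(G)\}&\text{if all the $c_i$ are real},\\
\min\{2,s(G)\}&\text{otherwise.}\end{cases}$$

There are no exact overlaps. If $g_{iw}=g_{jw'}$, then $g_w$ and $g_{w'}$
are monic of the same positive degree, and
$(g_w-g_{w'})(g_w+g_{w'})=c_j-c_i$. Hence $g_w=g_{w'}$ and $i=j$, and we
conclude by induction.

Suppose that $\psi$ linearizes $G$. Each $g_i$ maps $\tri(0,1/2)$ into a
compact subset of itself, so every orbit in this disc approaches $A$. The
equation $\psi\circ g_1=a_1\psi+b_1$ therefore extends $\psi$ to the
disc, where
$$2z\,\psi'(z^2+c_i)=a_i\psi'(z)\qquad\text{for all }i.$$
Thus $\psi'$ vanishes at $0$, and hence at $\sqrt{-c_1}\ne0$. If $z\ne0$
is a zero of $\psi'$, then so are $g_1(z)$ and $g_2(z)$, and one of these
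is nonzero. We obtain zeros of $\psi'$ arbitrarily close to $A$, although
$\psi$ is univalent on $U$. So $G$ is nonlinear.

If all $c_i$ are real, then $A\subset\R$. If $c_i$ is not real, then
neither is the fixed point $x$ of $g_i$ nor its multiplier $2x$, so
$d=2$. The claim now follows from Corollary~\ref{sets}.
\end{example}

\begin{example}
Let $g_i(z)=1/(z+c_i)$, where $N\ge2$ and the $c_i$ are distinct with
positive real parts. These maps form a conformal IFS on
$\{\mathrm{Re}\,z>-\epsilon\}$ for small $\epsilon>0$, and $\mu$ is the
law of the continued fraction with independent digits $c_i$. The Koenigs
function of $g_i$ is a M\"obius map with its pole at the repelling fixed
point. Different $g_i$ have no common fixed point, so $G$ is nonlinear.
Hence $\dim\mu=\min\{d,h/\chi\}$ for all choices of digits and weights.
\end{example}

\begin{example}\label{product}
Let $t_1,\dots,t_{50}$ be real numbers which are linearly independent
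over the rationals. Consider the $100$ maps $z\mapsto z/10+t_j+ik$, with
$1\le j\le50$ and $k\in\{0,1\}$, on a large disc. They satisfy (I), have
no exact overlaps, and give $s(G)=2$. The attractor is the product of a
perfect subset of $\R$ with a Cantor set of dimension $\log2/\log10$.
Hence $d=2$, but $\dim_HA\le1+\log2/\log10<2$. So Theorem~\ref{main} and
Corollary~\ref{sets} fail without the hypothesis that $G$ is nonlinear.
\end{example}

\end{document}
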